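\documentclass{amsart}
\usepackage{amssymb,amsmath,esint,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\data}{\mathsf{data}}

\begin{document}

\title[Second-order Calder\'on--Zygmund estimates]{Second-order Calder\'on--Zygmund estimates for $p$-Laplace double obstacle problems with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the second-order Calder\'on--Zygmund inequality for the $p$-Laplacian for all $p\ge2$, $n\ge2$ and $1<q<\infty$: the $L^q$ norm of $\Delta_pu$ controls that of the full gradient of $|Du|^{p-2}Du$. It follows from a global weighted maximal function estimate for double obstacle problems with measure data, which also has a weak type endpoint. The proof takes as input the recently established $C^{p'}$ estimate for $p$-harmonic functions. The restriction $p\ge2$ is necessary.
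\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and let $\mu$ be a finite signed Radon measure on $\Omega$. This paper deals with the problem
\begin{equation}\label{eq}
-\ddiv\ma(Du,x)=\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
under the constraint $\psi_1\le u\le\psi_2$. The vector field is
\begin{equation}\label{a}
\ma(\xi,x)=\big(G(x)\xi\cdot\xi\big)^{\frac{p-2}2}G(x)\xi,\qquad 2\le p<\infty,
\end{equation}
where $G(x)$ is a symmetric matrix with
\begin{equation}\label{G}
\Lambda^{-1}I\le G(x)\le\Lambda I,\qquad |G(x)-G(y)|\le L|x-y|\qquad(x,y\in\R^n).
\end{equation}
The choice $G=I$ gives the $p$-Laplacian. The obstacles $\psi_1,\psi_2\in W^{1,p}(\Omega)$ satisfy
\begin{equation}\label{psi}
\psi_1\le\psi_2\ \text{in }\Omega,\quad \psi_1\le0\le\psi_2\ \text{on }\partial\Omega,\quad \Psi_k:=\ddiv\ma(D\psi_k,\cdot)\in L^1(\Omega).
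\end{equation}
Either obstacle may be absent, in which case the corresponding $\Psi_k$ is $0$. All data are extended by zero outside $\Omega$.

Byun, Cho and Park \cite{BCP} estimated $\int_\Omega|Du|^q\,dx$, for every $0<q<\infty$, by the fractional maximal functions of order one of $\mu$, $\Psi_1$ and $\Psi_2$. Their result allows variable exponents and rough domains, and it belongs to the nonlinear Calder\'on--Zygmund theory developed in \cite{Iwa,CP,BW,Min,Phu}. Estimates of this kind recover one of the two derivatives in the equation, whereas the theorem of Calder\'on and Zygmund for the Laplacian recovers both. Its nonlinear counterpart should say that the whole gradient of the flux $\ma(Du,\cdot)$ is as integrable as its divergence. We prove this in the form
\begin{equation}\label{goal}
\int_\Omega\big|D[\ma(Du,x)]\big|^q\,dx\le c\int_\Omega\big(\M(\mu)+\M(\Psi_1)+\M(\Psi_2)\big)^q\,dx
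\end{equation}
for every $0<q<\infty$. Here $\M(\mu)(x):=\sup_{r>0}|\mu|(B_r(x))/|B_r|$ is the Hardy--Littlewood maximal function.

Solutions are understood as in Scheven \cite{Sch} and \cite{BCP}. Set
$$\mathcal A:=\{\varphi\in W^{1,p}_0(\Omega):\psi_1\le\varphi\le\psi_2\text{ a.e.}\}.$$

\begin{definition}\label{def}
A function $u$ is a \emph{limit of approximating solutions} if there are $\mu_i\in L^1(\Omega)\cap W^{-1,p'}(\Omega)$ and $u_i\in\mathcal A$ with the following properties:
\begin{enumerate}[\rm(i)]
\item $\mu_i\overset{*}{\rightharpoonup}\mu$, and $\limsup_i|\mu_i|(O)\le|\mu|(\overline O)$ for all open $O\subset\R^n$;
\item $u_i\to u$ in $W^{1,p-1}(\Omega)$;
\item for every $i$,
\begin{equation}\label{VI}
\int_\Omega\ma(Du_i,x)\cdot D(\varphi-u_i)\,dx\ge\langle\mu_i,\varphi-u_i\rangle\qquad\text{for all }\varphi\in\mathcal A.
\end{equation}
\end{enumerate}
\end{definition}

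Such limits exist \cite{BG,Sch,BCP}. When $\mu\in L^1(\Omega)\cap W^{-1,p'}(\Omega)$, the variational solution is one of them.

We use one deep fact about the homogeneous equation, namely the case of zero right-hand side in the former $C^{p'}$-regularity conjecture.

\begin{theorem}[\cite{Oh}]\label{thmA}
Let $n\ge2$ and $p>2$. Every bounded $p$-harmonic function $v$ in $B_1$ satisfies
$$\|Dv\|_{C^{0,1/(p-1)}(B_{1/2})}\le c(n,p)\|v\|_{L^\infty(B_1)}.$$
\end{theorem}

For $n=2$ this is in \cite{IM,ATU}. For $n\ge3$ it was proved for $p$ near $2$ in \cite{LL}, for large $p$ in \cite{MWZ}, and for all $p>2$ in the recent preprint \cite{Oh}, by a computer-assisted argument. We quote Theorem~\ref{thmA} without reproving it. It enters only through Lemma~\ref{lip}.

Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega$ be a bounded $C^{1,1}$ domain and assume \eqref{a}--\eqref{psi}. Let $u$ be any limit of approximating solutions, and put
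$$S:=\ma(Du,\cdot),\qquad\lambda:=|\mu|+(|\Psi_1|+|\Psi_2|)\,dx.$$
Then $S$ has an approximate gradient $DS$ a.e.\ in $\Omega$. For every $0<q<\infty$ and every weight $\omega\in A_\infty$,
\begin{equation}\label{main1}
\int_\Omega\big(|S|+|DS|\big)^q\,\omega\,dx\le c\int_\Omega\M(\lambda)^q\,\omega\,dx,
\end{equation}
where $c$ depends only on $n,p,\Lambda,L,\Omega,q$ and the $A_\infty$ constants of $\omega$. Moreover,
\begin{equation}\label{main2}
\sup_{t>0}\,t\,\big|\{x\in\Omega:|DS|>t\}\big|\le c(n,p,\Lambda,L,\Omega)\,\lambda(\Omega).
\end{equation}
If $\M(\lambda)\in L^1(\Omega)$, then $S\in W^{1,1}(\Omega;\R^n)$ and $DS$ is its weak gradient.
\end{theorem}

\begin{corollary}\label{cor}
Let $1<q<\infty$.
\begin{enumerate}[\rm(i)]
\item In the setting of Theorem~\ref{main}, if $\omega\in A_q$ and $\mu,\Psi_1,\Psi_2\in L^q_\omega(\Omega)$, then
$$\|\ma(Du,\cdot)\|_{W^{1,q}_\omega(\Omega)}\le c\big(\|\mu\|_{L^q_\omega(\Omega)}+\|\Psi_1\|_{L^q_\omega(\Omega)}+\|\Psi_2\|_{L^q_\omega(\Omega)}\big).$$
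In the absence of obstacles the two sides are comparable.
\item If $u\in W^{1,p}(B_{2R})$ and $\Delta_pu\in L^q(B_{2R})$, then $|Du|^{p-2}Du\in W^{1,q}(B_R;\R^n)$, and with $c=c(n,p,q)$,
$$\Big(\fint_{B_R}\big|D(|Du|^{p-2}Du)\big|^qdx\Big)^{\frac1q}\le c\Big(\fint_{B_{2R}}|\Delta_pu|^qdx\Big)^{\frac1q}+\frac cR\fint_{B_{2R}}|Du|^{p-1}dx.$$
In particular, $\|D(|Du|^{p-2}Du)\|_{L^q(\R^n)}\le c\|\Delta_pu\|_{L^q(\R^n)}$ for all $u\in C_c^\infty(\R^n)$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}[\rm(i)]
\item The range of $p$ is optimal. There is a nonzero planar $p$-harmonic function whose flux is homogeneous of degree
$$\beta=\tfrac16\big(p+\sqrt{p^2+12(p-1)}\big);$$
see \cite{Aro,IM}. If $1<p<2$, then $\beta<1$, and this flux is not in $W^{1,q}_{\rm loc}$ for $q\ge2/(1-\beta)$. Adding dummy variables shows that Corollary~\ref{cor}(ii) fails in every dimension for such $p$ and $q$.
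\item An input of nearly the strength of Theorem~\ref{thmA} is unavoidable. By Morrey's inequality, Corollary~\ref{cor}(ii) implies that $p$-harmonic functions are $C^{1,\alpha}$ for all $\alpha<1/(p-1)$.
\item Theorem~\ref{main} does not contain the result of \cite{BCP}. A second derivative cannot be gained with BMO coefficients or Reifenberg flat boundaries, even for $p=2$, and we do not treat variable exponents.
\item The estimates hold for \emph{every} limit of approximating solutions. Without obstacles, uniqueness results for such limits were obtained recently in \cite{DKM,Har}. With obstacles, the uniqueness question mentioned in \cite{BCP} has a negative answer; see Remark~\ref{nonunique}.
\end{enumerate}
\end{remark}

The closest earlier result is due to Cianchi and Maz'ya \cite{CM}, who proved the two-sided estimate for the flux when $q=2$, for all $p>1$. Second-order estimates with other exponents are known under a Cordes type condition, which forces $p$ to be close to $2$ in dependence on $q$ \cite{MRS,GM}. Differentiability of the flux of any order less than one was obtained by Avelin, Kuusi and Mingione \cite{AKM} for measure data, and by Balci, Diening and Weimar \cite{BDW} in Besov scales in the plane. To our knowledge, for a fixed $p>2$ and $n\ge3$, Corollary~\ref{cor} was not known for large $q$, even in the interior and without obstacles or weights.

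The difficulty is that no comparison estimate is available for the gradients of two fluxes, since the linearized equation degenerates on a critical set about which little is known. We proceed in three steps. First, we change $u$ on a set of small measure so that its right-hand side becomes small in $L^\infty$. This is a nonlinear form of partial balayage \cite{GS}; for the Riesz transforms, an obstacle problem replaces the Calder\'on--Zygmund decomposition in a similar way in \cite{OSS}. Second, we show by compactness that the gradient of the modified flux is close in $L^2$ to a bounded field. Strong convergence across the critical set comes from the null Lagrangian that underlies \cite{CM,GM}. Third, an iteration in the spirit of Cotlar's inequality carries this information back to the original flux, in terms of Calder\'on's maximal function \cite{Cal,DS}. Maximal functions of this type were used for measure data problems in \cite{KM}. A level set argument as in \cite{CF,CP,Min} finishes the proof.

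Section~\ref{s2} collects notation and three auxiliary lemmas. Section~\ref{s3} reduces the obstacle problem to an equation. The three steps above are carried out in Section~\ref{s4}, and Section~\ref{s5} contains the proofs of the main results.

\section{Preliminaries}\label{s2}

Unless stated otherwise, $c$ depends only on $\data:=(n,p,\Lambda)$. In particular it does not depend on $L$. We write $(F)_B$ for the mean of $F$ over $B$, and $T_k(t):=\max\{-k,\min\{t,k\}\}$. For a vector field $V$ we set $(DV)_{ij}=\partial_jV_i$, and for a matrix $M$ we set $\sk M:=M-M^T$. If $u\in W^{1,p}(U)$ solves $-\ddiv\ma(Du,x)=f\in L^1(U)$ in distributions, then by approximation every function in $W^{1,p}_0(U)\cap L^\infty(U)$ is an admissible test function.

Since $p\ge2$, the following standard estimates hold, with constants depending on $\data$:
\begin{equation}\label{str}
\begin{aligned}
(\ma(\eta,x)-\ma(\xi,x))\cdot(\eta-\xi)&\approx(|\xi|+|\eta|)^{p-2}|\eta-\xi|^2\\
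&\approx|\xi|^{p-2}|\eta-\xi|^2+|\eta-\xi|^p,\\
|\ma(\eta,x)-\ma(\xi,x)|&\approx|\xi|^{p-2}|\eta-\xi|+|\eta-\xi|^{p-1},\\
|\ma(\xi,x)-\ma(\xi,y)|&\le cL|x-y||\xi|^{p-1}.
\end{aligned}
\end{equation}
The map $\ma(\cdot,x)$ is a homeomorphism of $\R^n$ with inverse $\tau\mapsto(G^{-1}\tau\cdot\tau)^{(p'-2)/2}G^{-1}\tau$. We put
\begin{equation}\label{P}
P(\tau,G):=G+(p-2)\frac{\tau\otimes\tau}{G^{-1}\tau\cdot\tau}\quad(\tau\ne0),\qquad P(0,G):=G.
\end{equation}
Then $G\le P\le(p-1)G$, and for $\xi\neq0$ the matrix $D_\xi\ma(\xi,x)$ is a positive multiple of $P(\ma(\xi,x),G(x))$.

A weight $\omega$ belongs to $A_\infty$ if there are $c_\omega,\vartheta>0$ such that
\begin{equation}\label{Ainf}
\omega(F)\le c_\omega\big(|F|/|Q|\big)^\vartheta\omega(Q)
\end{equation}
for all cubes $Q$ and all measurable $F\subset Q$. Such weights are doubling.

For an integrable vector field $S$, define
$$E(S;x,r):=\frac1r\fint_{B_r(x)}|S-(S)_{B_r(x)}|\,dy,\qquad\NN_RS(x):=\sup_{0<r\le R}E(S;x,r).$$
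The function $\NN_RS$ is lower semicontinuous, and
\begin{equation}\label{incl}
E(S;x,r)\le2(\rho/r)^{n+1}E(S;y,\rho)\qquad\text{if }B_r(x)\subset B_\rho(y).
\end{equation}
The next lemma is classical \cite{Cal,DS}.

\begin{lemma}\label{calderon}
Let $S$ be integrable in the $R$-neighborhood of an open set $U$.
\begin{enumerate}[\rm(i)]
\item For $x\in U$ and $r\le\rho\le R$ we have $|(S)_{B_r(x)}-(S)_{B_\rho(x)}|\le c\rho\,\NN_RS(x)$. At Lebesgue points the same holds with $S(x)$ in place of $(S)_{B_r(x)}$.
\item If $\NN_RS<\infty$ a.e.\ in $U$, then $S$ is approximately differentiable a.e.\ in $U$, and $|DS|\le c\,\NN_RS$.
\item If $\NN_RS\in L^1(U)$, then $S\in W^{1,1}(U;\R^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), sum the differences of the means over dyadic radii. It follows that
$$|S(x)-S(y)|\le c|x-y|\big(\NN_RS(x)+\NN_RS(y)\big)$$
for Lebesgue points with $|x-y|\le R/2$. Rademacher's theorem on the sets $\{\NN_RS\le k\}$, $k$ rational, gives (ii). For (iii), the mollifications of $S$ satisfy $|D(S*\phi_r)|\le cE(S;\cdot,r)\le c\,\NN_RS$, so their gradients are weakly precompact in $L^1(U)$.
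\end{proof}

We also need a variant of the estimate of Boccardo and Gallou\"et \cite{BG}.

\begin{lemma}\label{BGlem}
Let $m\ge2$ and let $B$ be a ball. Let $Z\in W^{1,m-1}(B)$ have zero mean or zero trace, and let $F\ge0$ satisfy
$$\int_{B\cap\{|Z|<k\}}F^m\,dx\le Kk\qquad\text{for all }k\ge1.$$
Then there are $s=s(n,m)>1$ and $c=c(n,m,K,|B|)$ such that:
\begin{enumerate}[\rm(i)]
\item $\int_BF^{(m-1)s}\,dx\le c\big(1+\int_B|DZ|^{m-1}\,dx\big)^{3/4}$;
\item if in addition $|DZ|\le F+F_0$ with $\int_BF_0^{m-1}\,dx\le K$, then $\int_B|DZ|^{m-1}\,dx\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varkappa=1+1/n$ and $X=\int_B|DZ|^{m-1}dx$. Choose $s>1$ so close to $1$ that $\beta:=\varkappa(m-t)/s>1$, where $t:=(m-1)s$. Splitting $B$ according to the dyadic size of $|Z|$ gives $\int_BF^m(1+|Z|)^{-\beta}dx\le c$. Since $\beta t/(m-t)=\varkappa(m-1)$, the H\"older and Sobolev--Poincar\'e inequalities yield
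$$\int_BF^t\,dx\le c\Big(\int_B(1+|Z|)^{\varkappa(m-1)}dx\Big)^{1-t/m}\le c(1+X)^{\varkappa(1-t/m)}.$$
The last exponent is at most $\varkappa/m\le3/4$, which proves (i). In case (ii) we obtain $X\le c+c(1+X)^{3/4}$, and $X$ is finite.
\end{proof}

The last lemma of this section requires no continuity of the coefficients.

\begin{lemma}\label{garding}
Let $P(x)$ be measurable and symmetric, with $\Lambda^{-1}I\le P\le(p-1)\Lambda I$. For $\rho<\rho'$ and $V\in W^{1,2}(B_{\rho'};\R^n)$,
$$\|DV\|_{L^2(B_\rho)}\le c\Big\||\ddiv V|+|\sk(P^{-1}DV)|+\frac{|V|}{\rho'-\rho}\Big\|_{L^2(B_{\rho'})}.$$
\end{lemma}

\begin{proof}
Write a matrix $M$ as $P(H+K)$, with $H$ symmetric and $K=\frac12\sk(P^{-1}M)$. Since $\tr[(PH)^2]=|P^{1/2}HP^{1/2}|^2\ge\Lambda^{-2}|H|^2$, Young's inequality gives
\begin{equation}\label{alg}
c^{-1}|M|^2\le\tr(M^2)+c|\sk(P^{-1}M)|^2.
\end{equation}
On the other hand, in distributions,
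$$\tr[(DV)^2]-(\ddiv V)^2=\ddiv\big((DV)V-V\ddiv V\big).$$
Hence, for a cutoff function $\eta$ between $B_\rho$ and $B_{\rho'}$,
$$\int\eta^2\tr[(DV)^2]\,dx\le\int\eta^2(\ddiv V)^2dx+c\int\eta|D\eta||V||DV|\,dx.$$
Combine this with \eqref{alg} for $M=DV$, and absorb the last factor $\eta|DV|$.
\end{proof}

\section{Reduction to an equation}\label{s3}

The obstacles are removed by an inequality of Lewy--Stampacchia type \cite{LS}.

\begin{lemma}\label{LSlem}
If $u_i\in\mathcal A$ solves \eqref{VI}, then $f_i:=-\ddiv\ma(Du_i,\cdot)$ belongs to $L^1(\Omega)$, and
$$|f_i|\le|\mu_i|+|\Psi_1|+|\Psi_2|.$$
\end{lemma}

\begin{proof}
Write $S_i=\ma(Du_i,\cdot)$ and $Y=S_i-\ma(D\psi_2,\cdot)$. Let $0\le\varphi\in C_c^\infty(\Omega)$ and $\theta=\min\{1,(\psi_2-u_i)/\varepsilon\}$. Then $u_i+t\varphi\theta\in\mathcal A$ for small $t>0$, so
$$\int_\Omega S_i\cdot D(\varphi\theta)\,dx\ge-\int_\Omega|\mu_i|\varphi\,dx.$$
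Furthermore,
\begin{align*}
\int_\Omega S_i\cdot D(\varphi(1-\theta))\,dx&=-\int_\Omega\Psi_2\varphi(1-\theta)\,dx+\int_\Omega(1-\theta)Y\cdot D\varphi\,dx\\
&\quad+\frac1\varepsilon\int_{\{\psi_2-u_i<\varepsilon\}}\varphi\,Y\cdot(Du_i-D\psi_2)\,dx.
\end{align*}
The last term is nonnegative. The middle term tends to zero as $\varepsilon\to0$, because $Y=0$ a.e.\ on $\{u_i=\psi_2\}$. Adding the two relations gives $f_i\ge-|\mu_i|-|\Psi_2|$ in distributions. If $\psi_2$ is absent, take $\theta=1$. In the same way, $f_i\le|\mu_i|+|\Psi_1|$. A distribution lying between two integrable functions is an integrable function.
\end{proof}

Thus, in the setting of Theorem~\ref{main},
\begin{equation}\label{lim}
\ma(Du_i,\cdot)\to S\ \text{ in }L^1(\Omega),\qquad\limsup_{i\to\infty}\int_{O\cap\Omega}|f_i|\,dx\le\lambda(\overline O)
\end{equation}
for every open $O\subset\R^n$. Testing with $T_k(u_i)$ gives $\int_{\{|u_i|<k\}}|Du_i|^pdx\le ck\|f_i\|_{L^1(\Omega)}$. We normalize $\|f_i\|_{L^1(\Omega)}$ by homogeneity, apply Lemma~\ref{BGlem}(ii) in a ball containing $\Omega$, and let $i\to\infty$. This gives
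\begin{equation}\label{L1}
\|S\|_{L^1(\Omega)}\le c\,\lambda(\Omega)\le c\inf_\Omega\M(\lambda),\qquad c=c(\data,\Omega).
\end{equation}
The interior estimates will use only the following property.

\begin{definition}
Let $U$ be open and let $\lambda$ be a finite nonnegative measure on $\R^n$. A field $S\in L^1(U;\R^n)$ is \emph{$\lambda$-approximable in $U$} if there are $u_i\in W^{1,p}(U)$ and $f_i\in L^1(U)$ such that $-\ddiv\ma(Du_i,x)=f_i$ in $U$, $\ma(Du_i,\cdot)\to S$ in $L^1(U)$, and
$$\limsup_{i\to\infty}\int_O|f_i|\,dx\le\lambda(\overline O)\qquad\text{for all open }O\Subset U.$$
\end{definition}

\begin{remark}\label{nonunique}
Let $p\le n$, $\psi_1=-1$, $\psi_2=1$ and $\mu=dx$. Take a grid of mesh $1/i$. Define $\mu_i$ by spreading the mass of each grid cube contained in $\Omega$ over a small concentric ball. Points have zero $p$-capacity, so the balls can be taken so small that some $\varphi_i\in\mathcal A$ equals $1$ on them and satisfies $\|D\varphi_i\|_{L^p}\le1/i$. Then \eqref{VI} gives
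$$\int_\Omega\ma(Du_i,x)\cdot D(\varphi_i-u_i)\,dx\ge\int_\Omega\mu_i(1-u_i)\,dx\ge0,$$
whence $\|Du_i\|_{L^p}\le c/i$. So $0$ is a limit of approximating solutions, and so is the variational solution, which is not $0$. For linear obstacle problems, instability under weak-$*$ convergence of the data was observed in \cite{DL}.
\end{remark}

\section{Comparison estimates}\label{s4}

Throughout this section $u$ is a $W^{1,p}$ solution of
\begin{equation}\label{eqf}
-\ddiv\ma(Du,x)=f\in L^1
\end{equation}
in the ball under consideration, $S:=\ma(Du,\cdot)$, and $\sigma\in\R^n$ is a constant vector. It is essential that no constant degenerates as $|\sigma|\to\infty$. We begin with a reverse H\"older inequality for $S-\sigma$.

\begin{lemma}\label{RH}
There is $s=s(n,p)>1$ such that, if \eqref{eqf} holds in $B_{2r}(x_0)$, then
$$\Big(\fint_{B_r(x_0)}|S-\sigma|^sdx\Big)^{\frac1s}\le c\fint_{B_{2r}(x_0)}\big(|S-\sigma|+r|f|+Lr|\sigma|\big)\,dx.$$
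\end{lemma}

\begin{proof}
By scaling and homogeneity we may assume that $x_0=0$, $r=1$, and that the mean on the right equals $1$. Choose $\xi$ with $\ma(\xi,0)=\sigma$, and put
$$b=|\xi|^{p-2},\qquad z=u-\xi\cdot x-(u)_{B_2},\qquad Y=S-\ma(\xi,\cdot).$$
By \eqref{str}, we have $|\ma(\xi,x)-\sigma|+|\ddiv_x\ma(\xi,x)|\le c$ in $B_2$. Hence $Y$ and $\ddiv Y$ are bounded by $c$ in $L^1(B_2)$. Also by \eqref{str},
$$|Y|\approx b|Dz|+|Dz|^{p-1},\qquad Y\cdot Dz\approx b|Dz|^2+|Dz|^p.$$
Testing with $\eta T_k(z)$, where $\eta$ is a cutoff function between $B_1$ and $B_2$, we get
$$\int_{B_1\cap\{|z|<k\}}\big(b|Dz|^2+|Dz|^p\big)dx\le ck\qquad\text{for all }k>0.$$
Apply Lemma~\ref{BGlem}(i) in $B_2$ with $F=|DZ|\chi_{B_1}$, once with $(m,Z)=(p,z)$ and once with $(m,Z)=(2,bz)$. In both cases $\int_{B_2}|DZ|^{m-1}dx\le c\|Y\|_{L^1(B_2)}\le c$. Thus $|Dz|^{p-1}$ and $b|Dz|$ are bounded in $L^s(B_1)$, and so is $S-\sigma$.
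\end{proof}

Next we modify $u$ on a small set to make its right-hand side bounded.

\begin{lemma}\label{bal}
Let \eqref{eqf} hold in $B_8$, let $0<\kappa\le1$, and assume
$$\fint_{B_8}|S-\sigma|\,dx\le1,\qquad\fint_{B_8}|f|\,dx\le1,\qquad L|\sigma|\le1.$$
Then there is $w\in u+W^{1,p}_0(B_8)$ such that $W:=\ma(Dw,\cdot)$ satisfies
$$|\ddiv W|\le\kappa,\qquad|\{w\ne u\}|\le\frac1\kappa\int_{B_8}|f|\,dx,\qquad\fint_{B_8}|W-\sigma|\,dx\le c_1,$$
with $c_1=c_1(\data)$.
\end{lemma}

\begin{proof}
Let $w$ minimize
$$\int_{B_8}\Big(\frac1p(GDw\cdot Dw)^{p/2}+\kappa|w-u|\Big)dx$$
over $u+W^{1,p}_0(B_8)$, and put $\zeta=u-w$. Taking one-sided variations, we find
$$\Big|\int W\cdot D\varphi\,dx-\kappa\int_{\{\zeta\ne0\}}\varphi\sgn\zeta\,dx\Big|\le\kappa\int_{\{\zeta=0\}}|\varphi|\,dx$$
for all $\varphi\in W^{1,p}_0(B_8)$. Therefore $-\ddiv W=g$, where $|g|\le\kappa$ and $g=\kappa\sgn\zeta$ on $\{\zeta\ne0\}$. Testing the difference of the two equations with $T_k(\zeta)$ gives
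\begin{equation}\label{test}
0\le c^{-1}\int_{\{|\zeta|<k\}}(|Du|+|Dw|)^{p-2}|D\zeta|^2dx\le\int_{B_8}(f-g)T_k(\zeta)\,dx\le ck.
\end{equation}
Dividing by $k$ and letting $k\to0$, we obtain $\kappa|\{\zeta\ne0\}|\le\int_{B_8}|f|\,dx$.

It remains to bound $W-\sigma$. Let $\xi$, $b$ and $Y$ be as in the previous proof, so that $\|Y\|_{L^1(B_8)}\le c$. By \eqref{test} and Lemma~\ref{BGlem}(ii) with $m=p$, we have $\int_{B_8}|D\zeta|^{p-1}dx\le c$.

On the set $H=\{|D\zeta|>|Du-\xi|\}$ we have $|\xi|\le2(|Du|+|Dw|)$. So \eqref{test} shows that $Z=b\zeta$ satisfies
$$\int_{H\cap\{|Z|<k\}}|DZ|^2dx\le ck.$$
Outside $H$ we have $|DZ|\le b|Du-\xi|\le c|Y|$. Lemma~\ref{BGlem}(ii) with $m=2$ and $F=|DZ|\chi_H$ now gives $\int_{B_8}b|D\zeta|\,dx\le c$. Finally, by \eqref{str},
$$|W-\sigma|\le c\big(1+|Y|+b|D\zeta|+|D\zeta|^{p-1}\big).\qedhere$$
\end{proof}

The next lemma is a version of the $L^2$ estimate of \cite{CM} with Lipschitz coefficients and with a constant vector subtracted.

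\begin{lemma}\label{L2}
Let $L\le1$, $w\in W^{1,p}(B_8)$ and $W=\ma(Dw,\cdot)$, and suppose that $-\ddiv W=g\in L^\infty(B_8)$. Then $W\in W^{1,2}(B_6;\R^n)$, and
\begin{gather}
\|W-\sigma\|_{W^{1,2}(B_6)}\le c\big(\|W-\sigma\|_{L^1(B_8)}+\|g\|_{L^\infty(B_8)}+L|\sigma|\big),\label{L2a}\\
\big|\sk\big(P(W,G)^{-1}DW\big)\big|\le cL|W|\qquad\text{a.e.\ in }B_6.\label{L2b}
\end{gather}
\end{lemma}

\begin{proof}
Let $G_j$ and $g_j$ be mollifications of $G$ and $g$, and set
$$\ma_j(\xi,x)=\big(j^{-1}+G_j\xi\cdot\xi\big)^{\frac{p-2}2}G_j\xi.$$
Let $w_j\in w+W^{1,p}_0(B_8)$ solve $-\ddiv\ma_j(Dw_j,x)=g_j$. These solutions are smooth in $B_8$ \cite{LU}. Testing with $w_j-w$ and using monotonicity shows that $w_j\to w$ in $W^{1,p}(B_8)$. Hence $W_j:=\ma_j(Dw_j,\cdot)\to W$ in $L^{p'}(B_8)$, and we may assume that $Dw_j\to Dw$ a.e.

By the chain rule, $DW_j$ is the sum of a scalar multiple of $P_jD^2w_j$ and a matrix of norm at most $cL|W_j|$, where
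$$P_j=G_j+(p-2)\frac{G_jDw_j\otimes G_jDw_j}{j^{-1}+G_jDw_j\cdot Dw_j}.$$
Since $D^2w_j$ is symmetric,
\begin{equation}\label{skj}
|\sk(P_j^{-1}DW_j)|\le cL|W_j|.
\end{equation}
Lemma~\ref{garding}, applied to $V=W_j-\sigma$, gives for $6\le\rho<\rho'\le7$
$$\|DV\|_{L^2(B_\rho)}\le c\big(\|g\|_{L^\infty}+L|\sigma|\big)+\frac c{\rho'-\rho}\|V\|_{L^2(B_{\rho'})}.$$
We insert the interpolation inequality
$$\|V\|_{L^2(B_{\rho'})}\le\theta\|DV\|_{L^2(B_{\rho'})}+c\theta^{-n/2}\|V\|_{L^1(B_{\rho'})},$$
with $\theta$ a small multiple of $\rho'-\rho$. The iteration lemma \cite[Lemma~6.1]{Giu} then yields \eqref{L2a} for $W_j$, and hence for $W$.

Now $DW_j\rightharpoonup DW$ in $L^2(B_6)$, while $P_j^{-1}\to P(W,G)^{-1}$ boundedly a.e.\ on $\{W\ne0\}$. So \eqref{skj} passes to the limit on that set. On $\{W=0\}$ we have $DW=0$ a.e.
\end{proof}

We turn to the homogeneous equation.

\begin{lemma}\label{lip}
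Let $G$ be constant, and let $v\in W^{1,p}(B_6)$ solve $\ddiv\ma(Dv)=0$. Then $W=\ma(Dv)$ is Lipschitz in $B_5$, and
$$\|DW\|_{L^\infty(B_5)}\le c\fint_{B_6}|W-\sigma|\,dx.$$
\end{lemma}

\begin{proof}
For $p=2$ this is classical, so let $p>2$. By a linear change of variables, covering and homogeneity, it suffices to take $G=I$, assume $\fint_{B_4}|W-\sigma|\,dx\le1$, and show that $W$ has Lipschitz constant at most $c$ in $B_1$. The local boundedness of $p$-harmonic functions, Poincar\'e's inequality and Theorem~\ref{thmA} give
\begin{equation}\label{hol}
\|Dv\|_{C^{0,1/(p-1)}(B_2)}\le c\fint_{B_4}|Dv|\,dx\le c(1+|\sigma|)^{\frac1{p-1}}.
\end{equation}

Suppose that $\eta\ne0$ and $|Dv-\eta|\le|\eta|/2$ in $B_r(x)\subset B_2$. Then $v$ is smooth in this ball, and
\begin{equation}\label{ND}
|DW(x)|\le\frac cr|\eta|^{p-2}\fint_{B_r(x)}|Dv-\eta|\,dy.
\end{equation}
Indeed, rescale to $r=|\eta|=1$. The function $z=v-\eta\cdot y$ solves $\tr(P(Dv,I)D^2z)=0$. The coefficients are uniformly elliptic, and by Theorem~\ref{thmA} their H\"older norm in $B_{1/2}(x)$ is at most $c$. So \eqref{ND} follows from the Schauder estimate and Poincar\'e's inequality.

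Assume first that $|\sigma|\ge K$, with $K\ge1$ to be chosen, and let $\ma(\xi)=\sigma$. By \eqref{hol}, the H\"older norm of $Dv/|\xi|$ in $B_2$ is at most $c$. By \eqref{str},
$$|\xi|^{p-2}\fint_{B_2}|Dv-\xi|\,dx\le c,$$
so the mean of $|Dv-\xi|/|\xi|$ over $B_2$ is at most $c/K$. For $K=K(n,p)$ large, these two facts force $|Dv-\xi|\le|\xi|/2$ in $B_2$. Then \eqref{ND}, with $\eta=\xi$ and $r=1$, gives $|DW|\le c$ in $B_1$.

Assume now that $|\sigma|<K$. The left side of \eqref{hol} is then at most some $c_*=c_*(n,p)$. Let $x\in B_1$ with $\eta:=Dv(x)\ne0$, and take $r=(|\eta|/2c_*)^{p-1}\le1$. Then $|Dv-\eta|\le|\eta|/2$ in $B_r(x)$, and \eqref{ND} gives
$$|DW(x)|\le c|\eta|^{p-1}/r\le c.$$
Thus $W$ is continuous and has bounded gradient on the open set $B_1\cap\{W\ne0\}$. It is therefore Lipschitz in $B_1$ with the same bound.
\end{proof}

The following lemma replaces the missing comparison estimate for gradients of fluxes.

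\begin{lemma}\label{comp}
There is $N_0=N_0(\data)$ with the following property. For each $\varepsilon>0$ there is $\kappa=\kappa(\data,\varepsilon)\in(0,1]$ such that, if $w\in W^{1,p}(B_8)$ and $W=\ma(Dw,\cdot)$ satisfy
$$|\ddiv W|\le\kappa,\qquad\fint_{B_8}|W-\sigma|\,dx\le c_1,\qquad L(1+|\sigma|)\le\kappa,$$
then $\int_{B_4}(|DW|-N_0)_+^2\,dx\le\varepsilon$.
\end{lemma}

\begin{proof}
Consider sequences $G_j,L_j,w_j,W_j,\sigma_j$ that satisfy the assumptions with $\kappa=1/j$. It suffices to show that, along a subsequence, $DW_j$ converges in $L^2(B_4)$ to a field bounded by a constant $N_0(\data)$.

Put $V_j=W_j-\sigma_j$ and $P_j=P(W_j,G_j)$. By Lemma~\ref{L2}, the sequence $V_j$ is bounded in $W^{1,2}(B_6)$, and
\begin{equation}\label{small}
\ddiv V_j\to0,\qquad\sk(P_j^{-1}DV_j)\to0\qquad\text{in }L^2(B_6).
\end{equation}
After passing to a subsequence, $V_j\to V$ weakly in $W^{1,2}(B_6)$, strongly in $L^2(B_6)$ and a.e. Moreover $G_j$ converges uniformly in $B_8$ to a constant matrix $G_\infty$. The limit satisfies $\ddiv V=0$ and $\fint_{B_6}|V|\,dx\le c$. Passing to a further subsequence, we are in one of two cases.

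\emph{Case 1: $\sigma_j\to\sigma\in\R^n$.} Put $W=\sigma+V$. We have
$$Dw_j=(G_j^{-1}W_j\cdot W_j)^{\frac{p'-2}2}G_j^{-1}W_j$$
and $p'\le2$. Hence $Dw_j$ converges in $L^p(B_6)$, necessarily to a gradient $Dv$, and $W$ is the flux of $v$ for the matrix $G_\infty$. Since $\ddiv W=0$, Lemma~\ref{lip} gives $|DV|\le c$ in $B_5$. On $O:=\{W\ne0\}$ we have $P_j\to P_\infty:=P(W,G_\infty)$ a.e., while $DV=0$ a.e.\ in $B_6\setminus O$.

\emph{Case 2: $|\sigma_j|\to\infty$ and $\sigma_j/|\sigma_j|\to e$.} Then $W_j/|\sigma_j|\to e$ a.e. So $P_j$ converges a.e.\ in $O:=B_6$ to the constant matrix $P_\infty:=P(e,G_\infty)$. By \eqref{small}, the field $P_\infty^{-1}V$ is curl free. Thus $V=P_\infty D\phi$ with $\ddiv(P_\infty D\phi)=0$, and again $|DV|\le c$ in $B_5$.

In both cases, \eqref{small} and weak convergence give $\sk(P_\infty^{-1}DV)=0$ a.e.\ in $O$, and $DV$ vanishes a.e.\ outside $O$. By dominated convergence,
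$$\sk(P_j^{-1}DV)\to0\qquad\text{in }L^2(B_6).$$
We apply Lemma~\ref{garding} to $V_j-V$ with the coefficients $P_j$. All three terms on the right tend to zero. Therefore $DW_j=DV_j\to DV$ in $L^2(B_4)$.
\end{proof}

We now combine these lemmas. The point is that $N$ below does not depend on $\varepsilon$.

\begin{lemma}\label{key}
There is $N=N(\data)\ge1$ with the following property. For each $\varepsilon>0$ there is $\delta=\delta(\data,\varepsilon)>0$ such that, if $S$ is $\lambda$-approximable in a neighborhood of $\overline{B_{8r}(y)}$, $t>0$, and
\begin{equation}\label{keyhyp}
\fint_{B_{8r}(y)}|S-\sigma|\,dx<rt,\qquad\frac{\lambda(\overline{B_{8r}(y)})}{|B_{8r}|}<\delta t,\qquad L\Big(r+\frac{|\sigma|}t\Big)\le\delta,
\end{equation}
then
$$\big|\{x\in B_r(y):\NN_rS(x)>Nt\}\big|\le\varepsilon r^n.$$
\end{lemma}

\begin{proof}
\emph{Step 1. Reductions.} Replace $S(x)$ by $S(y+rx)/(rt)$. This changes $f$ into $f/t$, $L$ into $Lr$, and $\sigma$ into $\sigma/(rt)$. So we may assume that $y=0$ and $r=t=1$.

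Let $S_i$ be the approximating fluxes. For large $i$ they satisfy \eqref{keyhyp} with $|f_i|\,dx$ in place of $\lambda$. Also $\NN_1S\le\liminf_i\NN_1S_i$ in $B_1$. By Fatou's lemma, it suffices to treat $S=\ma(Du,\cdot)$ with $u$ as in \eqref{eqf} and
$$\fint_{B_8}|S-\sigma|\,dx\le1,\qquad\fint_{B_8}|f|\,dx\le\delta,\qquad L(1+|\sigma|)\le\delta.$$

\emph{Step 2. The exceptional set.} Given $\varepsilon'>0$, take $\kappa=\kappa(\data,\varepsilon')$ from Lemma~\ref{comp} and assume $\delta\le\kappa$. Let $w$ and $W$ be given by Lemma~\ref{bal}. For a number $\theta\in(0,1)$ to be fixed, call $x\in B_1$ \emph{good} if
$$\M\big((|DW|-N_0)_+\chi_{B_4}\big)(x)\le1,\quad\M(\chi_{\{w\ne u\}})(x)\le\theta,\quad\M(f\chi_{B_8})(x)\le1.$$
By Lemmas~\ref{bal} and \ref{comp} and the maximal theorem, the remaining points of $B_1$ form a set of measure at most
\begin{equation}\label{bad}
c\,\varepsilon'+\frac{c\,\delta}{\kappa\theta}.
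\end{equation}

\emph{Step 3. Iteration at a good point.} Let $x$ be good. For $j\ge0$ put
$$r_j=2^{1-j},\qquad B^j=B_{r_j}(x),\qquad\sigma_j=(W)_{B^j},\qquad\phi_j=\frac1{r_j}\fint_{B^j}|S-\sigma_j|\,dy.$$
By Poincar\'e's inequality, $E(W;x,r_j)\le c(N_0+1)\le c$. Hence $|\sigma_{j+1}-\sigma_j|\le cr_j$. Since also $|\sigma_0-\sigma|\le c$, we obtain $\phi_0\le c$ and $L|\sigma_j|\le c$ for all $j$. Lemma~\ref{RH}, with the vector $\sigma_{j+1}$, gives
$$\Big(\fint_{B^{j+1}}|S-\sigma_{j+1}|^sdy\Big)^{\frac1s}\le c\,r_j(\phi_j+1).$$
Now $S=W$ a.e.\ on $\{w=u\}$, and the set $\{w\ne u\}$ occupies at most a fraction $\theta$ of $B^{j+1}$. By H\"older's inequality,
$$\phi_{j+1}\le E(W;x,r_{j+1})+c\,\theta^{1-\frac1s}(\phi_j+1)\le c+c\,\theta^{1-\frac1s}\phi_j.$$
Fix $\theta=\theta(\data)$ so that the coefficient of $\phi_j$ is at most $1/2$. Then $\sup_j\phi_j\le c$. By \eqref{incl}, it follows that $\NN_1S(x)\le N(\data)$.

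Finally choose $\varepsilon'$, and then $\delta$, so that \eqref{bad} is at most $\varepsilon$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s5}

\subsection{Dyadic covering and the interior estimate}

\begin{proposition}\label{int}
Let $0<q<\infty$, and let $Q_0$ be a half-open cube with center $x_0$ and diameter $R$. Let $\omega\in L^1(Q_0)$ be a weight that satisfies \eqref{Ainf} for all cubes $Q\subset Q_0$. There are $\delta_0,c>0$, depending only on $\data,q,c_\omega,\vartheta$, with the following property. If $LR\le\delta_0$ and $S$ is $\lambda$-approximable in $B_{10R}(x_0)$, then
\begin{equation}\label{int1}
\int_{Q_0}(\NN_{5R}S)^q\omega\,dx\le c\int_{Q_0}\M(\lambda)^q\omega\,dx+c\,t_0^q\,\omega(Q_0),
\end{equation}
where $t_0:=R^{-1}\fint_{B_{10R}(x_0)}|S|\,dx$. With the constants corresponding to $q=1$ and $\omega=1$, we also have
\begin{equation}\label{int2}
\sup_{t>0}\,t\,|\{x\in Q_0:\NN_{5R}S>t\}|\le c\,\lambda(\R^n)+c\,t_0|Q_0|.
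\end{equation}
\end{proposition}

\begin{proof}
Write $\NN=\NN_{5R}S$ and fix $t>t_0$. The set $\{x\in Q_0:\NN>t\}$ is relatively open. It is therefore the disjoint union of the maximal dyadic subcubes of $Q_0$ that it contains. Let $Q$ be one of these cubes, with center $y$ and diameter $r$, and put $\sigma=(S)_{B_{8r}(y)}$. We claim that, for some $c_2=c_2(\data)\ge1$,
\begin{equation}\label{cube}
\begin{gathered}
E(S;x,\rho)\le c_2t\qquad(x\in Q,\ r\le\rho\le5R),\\
\fint_{B_{8r}(y)}|S-\sigma|\,dx<c_2rt,\qquad|\sigma|\le c_2Rt.
\end{gathered}
\end{equation}

If $Q=Q_0$, all three bounds follow from $t>t_0$. So does the first bound whenever $\rho\ge R$. If $Q\ne Q_0$, the dyadic parent of $Q$ contains a point $x_1$ with $\NN(x_1)\le t$. For $x\in Q$ and $r\le\rho\le R$ we have $B_\rho(x)\subset B_{3\rho}(x_1)$. Also $B_{8r}(y)\subset B_{10r}(x_1)$ and $10r\le5R$. So the first two bounds follow from \eqref{incl}. For the third, Lemma~\ref{calderon}(i) gives
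$$|\sigma|\le|(S)_{B_{10r}(x_1)}|+c\,rt\le|(S)_{B_{5R}(x_1)}|+cRt\le cRt.$$
This proves \eqref{cube}.

Put $K=c_2N$, which depends only on $\data$. Choose $\varepsilon$ so that
$$c_\omega(n^{n/2}\varepsilon)^\vartheta\le\tfrac12K^{-q}.$$
Take $\delta$ from Lemma~\ref{key}, and set $\delta_0=\delta/2$ and $\gamma=2^{-n}\delta$.

Suppose that $Q$ contains a point $x_2$ with $\M(\lambda)(x_2)\le\gamma t$. Since $\overline{B_{8r}(y)}\subset B_{9r}(x_2)$, the conditions \eqref{keyhyp} hold with $c_2t$ in place of $t$. Lemma~\ref{key} and the first line of \eqref{cube} then give
$$|Q\cap\{\NN>Kt\}|\le\varepsilon r^n=n^{n/2}\varepsilon|Q|.$$
If $Q$ contains no such point, then $Q\subset\{\M(\lambda)>\gamma t\}$.

Let $m(t)=\omega(Q_0\cap\{\NN>t\})$. Using \eqref{Ainf} and summing over the maximal cubes, we obtain
\begin{equation}\label{good}
m(Kt)\le\tfrac12K^{-q}m(t)+\omega\big(Q_0\cap\{\M(\lambda)>\gamma t\}\big)\qquad(t>t_0).
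\end{equation}
For $t\le t_0$ we simply use $m(Kt)\le\omega(Q_0)$. The quantity $I(T)=\int_0^Tqt^{q-1}m(t)\,dt$ is finite and nondecreasing in $T$, and \eqref{good} gives
$$K^{-q}I(KT)\le t_0^q\,\omega(Q_0)+\tfrac12K^{-q}I(T)+\gamma^{-q}\int_{Q_0}\M(\lambda)^q\omega\,dx.$$
Absorbing $I(T)$ and letting $T\to\infty$ proves \eqref{int1}. The same argument with $\sup_{t<T}t\,m(t)$ in place of $I(T)$, together with the weak type bound for $\M$, proves \eqref{int2}.
\end{proof}

\subsection{Flattening and reflection}\label{flat}

The class \eqref{a}--\eqref{G} is invariant under $C^{1,1}$ changes of variables. Indeed, let $\Phi$ be a $C^{1,1}$ diffeomorphism and $J=D\Phi$. If $u$ solves \eqref{eqf}, then $\tilde u=u\circ\Phi$ solves an equation of the same form, with matrix, flux and right-hand side
\begin{equation}\label{cov}
\begin{gathered}
\tilde G=|\det J|^{2/p}J^{-1}(G\circ\Phi)J^{-T},\\
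\tilde S=|\det J|\,J^{-1}(S\circ\Phi),\qquad\tilde f=|\det J|\,f\circ\Phi.
\end{gathered}
\end{equation}

Fix $x_0\in\partial\Omega$. We claim that there is such a map $\Phi$ on a ball $B_\rho$, with $\Phi(0)=x_0$, such that $\Phi(B_\rho^+)=\Omega\cap\Phi(B_\rho)$ and
\begin{equation}\label{orth}
\tilde G_{jn}=0\qquad\text{on }\{y_n=0\}\text{ for all }j<n.
\end{equation}
Here $B_\rho^+=B_\rho\cap\{y_n>0\}$. After the usual flattening we may assume that $x_0=0$ and that $\Omega$ coincides with $\{x_n>0\}$ near $0$. The field $h(y')=G(y',0)e_n/G_{nn}(y',0)$ is Lipschitz and has $h_n=1$. Take $\eta\in C_c^\infty(\R^{n-1})$ with $\int\eta=1$, and define
$$\Phi(y)=(y',0)+y_n\int h(y'+y_nz)\,\eta(z)\,dz.$$
Integration by parts in $z$ gives, for $j<n$,
\begin{align*}
\partial_j\Phi&=e_j-\int h(y'+y_nz)\,\partial_j\eta(z)\,dz,\\
\partial_n\Phi&=\int h(y'+y_nz)\big(\eta-\ddiv(z\eta)\big)(z)\,dz.
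\end{align*}
Hence $\Phi\in C^{1,1}$ and $\Phi_n=y_n$. On $\{y_n=0\}$ we have $Je_j=e_j$ for $j<n$, $Je_n=h$, and $\det J=1$. So $\Phi$ is a diffeomorphism near $0$, and on this hyperplane
$$\tilde Ge_n=J^{-1}Ge_n=G_{nn}e_n.$$
This is \eqref{orth}. The radius $\rho$ and all the bounds depend only on $\data$, $L$ and $\Omega$.

Now let $u_i$, $f_i$, $S$ and $\lambda$ be as in \eqref{lim}, and let $\mathsf R$ be the reflection in $\{y_n=0\}$. For $y_n<0$ put
\begin{gather*}
\tilde u_i(y)=-\tilde u_i(\mathsf Ry),\qquad\tilde f_i(y)=-\tilde f_i(\mathsf Ry),\\
\tilde G(y)=\mathsf R\tilde G(\mathsf Ry)\mathsf R,\qquad\tilde S(y)=-\mathsf R\tilde S(\mathsf Ry).
\end{gather*}
By \eqref{orth}, $\tilde G$ is Lipschitz in $B_\rho$. We extend it to $\R^n$ by composing with the projection onto $\overline{B_\rho}$. Since $u_i$ has zero trace, $\tilde u_i\in W^{1,p}(B_\rho)$. For $\varphi\in C_c^\infty(B_\rho)$, test the equation in $B_\rho^+$ with $\varphi-\varphi\circ\mathsf R$. This shows that $\tilde u_i$ solves the equation with matrix $\tilde G$ and right-hand side $\tilde f_i$ in all of $B_\rho$.

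Let $\tilde\lambda$ be the sum of the measure $F\mapsto\lambda(\Phi(F\cap B_\rho^+))$ and its mirror image. By \eqref{lim} and $\lambda(\partial\Omega)=0$, the field $\tilde S$ is $\tilde\lambda$-approximable in $B_\rho$. Finally, for $y\in B_\rho^+$ and $r>0$ we have $\tilde\lambda(B_r(y))\le2\lambda(B_{cr}(\Phi(y)))$, so
\begin{equation}\label{Mt}
\M(\tilde\lambda)\le c\,\M(\lambda)\circ\Phi\qquad\text{in }B_\rho^+.
\end{equation}

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
The constants may now depend on all the quantities listed in the theorem. Fix $x_0\in\partial\Omega$ and take $\Phi$ from Section~\ref{flat}. Put
$$Q_0=[-\ell,\ell)^{n-1}\times[0,2\ell),\qquad\tilde\omega=\omega\circ\Phi.$$
The image of a cube under $\Phi$ lies between two cubes of comparable size, and $\omega$ is doubling. Hence $\tilde\omega$ satisfies \eqref{Ainf} for the cubes contained in $Q_0$.

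Choose $\ell$ so small that Proposition~\ref{int} applies to $\tilde S$, both with $(q,\tilde\omega)$ and with $(1,1)$. By \eqref{L1}, the corresponding number $t_0$ satisfies
$$t_0\le c\,\lambda(\Omega)\le c\inf_\Omega\M(\lambda).$$
By \eqref{int2}, $\NN_{5R}\tilde S$ is finite a.e.\ in $Q_0$. The matrix relating $S\circ\Phi$ to $\tilde S$ in \eqref{cov} is Lipschitz. So Lemma~\ref{calderon} shows that $S$ is approximately differentiable a.e.\ in $\Phi(Q_0)$, and that
$$(|S|+|DS|)\circ\Phi\le c\big(\NN_{5R}\tilde S+t_0\big)\qquad\text{a.e.\ in }Q_0.$$
From \eqref{int1}, \eqref{int2} and \eqref{Mt} we conclude that
\begin{gather*}
\int_{\Phi(Q_0)}(|S|+|DS|)^q\omega\,dx\le c\int_\Omega\M(\lambda)^q\omega\,dx,\\
\sup_{t>0}\,t\,|\Phi(Q_0)\cap\{|DS|>t\}|\le c\,\lambda(\Omega).
\end{gather*}

The image of the interior of $Q_0$ contains $\Omega\cap B_{\ell/c}(x_0)$. The same estimates hold on small interior cubes, directly from Proposition~\ref{int}. A controlled finite number of these sets covers $\Omega$, and summation gives \eqref{main1}. Using the covering that corresponds to $q=1$ and $\omega=1$, we get \eqref{main2}.

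If $\M(\lambda)\in L^1(\Omega)$, then \eqref{int1} with $q=1$ and Lemma~\ref{calderon}(iii) show that $S\in W^{1,1}_{\rm loc}(\Omega;\R^n)$. Its weak gradient agrees a.e.\ with the approximate one, which is integrable over $\Omega$ by \eqref{main1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $\omega\in A_q$, the operator $\M$ is bounded on $L^q_\omega(\R^n)$ by Muckenhoupt's theorem, and $L^q_\omega(\Omega)\subset L^1(\Omega)$. So (i) follows from Theorem~\ref{main}. Without obstacles we have $\mu=-\ddiv S$, which gives the reverse inequality.

For (ii), the field $S=|Du|^{p-2}Du$ is $\lambda$-approximable in $B_{2R}$ with $\lambda=|\Delta_pu|\chi_{B_{2R}}\,dx$, by a constant sequence. Since $L=0$, Proposition~\ref{int} applies to cubes of any size. Cover $B_R$ by $c(n)$ cubes of diameter $R/20$ that meet $B_R$, and use \eqref{int1}, Lemma~\ref{calderon} and the maximal theorem. The last assertion follows on letting $R\to\infty$.
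\end{proof}

\end{document}
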